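\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\odd}{odd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algo}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Exact Sampling from Canonical Ensembles in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

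\begin{abstract}
Independent sets and matchings of a given size, equitable colourings and the Ising model at fixed magnetization are all Gibbs distributions conditioned on exact particle numbers. We show that, under general conditions, an exact sample from such a canonical ensemble costs only a constant factor more than an unconditioned one. As a consequence, a uniform independent set of size $k$ in a graph of maximum degree $\Delta$ can be generated in optimal expected time $O(\Delta k)$ at every density below the hardness threshold, with a constant that does not depend on $\Delta$. On bounded-degree graphs we obtain exact samplers with expected time $O(n)$ for the other three families. For equitable $q$-colourings the best previous sampler was approximate and had running time of order $n^{(q+1)/2}\log n$. The main idea is to embed an unconditioned sample in a random discrete cube, to impose the size constraint inside the cube, and to remove the resulting bias with a Bernoulli factory.
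\end{abstract}

\maketitle

\section{Introduction and Main Results}

Consider a finite set $\Omega$ of configurations, each carrying a weight $w(\sigma)>0$ and a size $X(\sigma)\in\Z^d$. The \emph{grand canonical} or \emph{Boltzmann} distribution with parameter $\theta\in\R^d$ and the \emph{canonical} distribution with size $k\in\Z^d$ are
\[
 \mu_\theta(\sigma)=\frac{w(\sigma)e^{\langle\theta,X(\sigma)\rangle}}{Z(\theta)}
 \qquad\text{and}\qquad
 \pi_k=\mu_\theta(\,\cdot\mid X=k),
\]
where $Z(\theta)$ is the normalizing constant. The second one does not depend on $\theta$. A sampler is \emph{exact} if its output has precisely the prescribed law. Most sampling techniques are designed for $\mu_\theta$, because the conditioning couples all parts of a configuration. One can pass from $\mu_\theta$ to $\pi_k$ by rejection, but for a system with $n$ sites this typically takes about $n^{d/2}$ attempts even at the best value of $\theta$. We are concerned with the question of whether a constant number of attempts is enough.

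When the sites are independent, it is well understood how to do better than plain rejection. Devroye~\cite{Dev} samples independent and identically distributed integers conditioned on their sum by applying rejection to their histogram only, and arranging the values afterwards. The probabilistic divide-and-conquer method of Arratia and DeSalvo~\cite{AD} samples one part of an object and accepts it with a probability proportional to the chance that the other part completes it to the correct size.

For interacting systems on graphs the work so far has concentrated on approximate samplers, whose output is within total variation distance $\eps$ of $\pi_k$. In the following examples $G=(V,E)$ has $n$ vertices and maximum degree at most $\Delta\ge3$.

\begin{example}\label{ex:main}
The following four canonical ensembles have been studied in detail, with $\Delta$ treated as a constant.
\begin{enumerate}
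\item \emph{Independent sets of size $k$.} Put
\[
 \lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}},
 \qquad
 \alpha_c(\Delta)=\frac{\lambda_c(\Delta)}{1+(\Delta+1)\lambda_c(\Delta)}.
\]
Davies and Perkins~\cite{DP} proved that approximate counting and sampling are tractable for densities $k/n$ below $\alpha_c(\Delta)$, and intractable above it unless $\mathrm{NP}=\mathrm{RP}$. Jain, Perkins, Sah and Sawhney~\cite{JPSS} gave a quasi-linear approximate sampler. Jain, Michelen, Pham and Vuong~\cite{JMPV} showed that the down-up walk mixes in $O(k\log(n/\eps))$ steps.
\item \emph{Matchings of size $k$.} If $k\le(1-\delta)\nu(G)$, where $\nu(G)$ is the matching number, the approximate sampler of~\cite{JPSS} takes time $O(n\log^4 n)$ for fixed $\eps$ and $\delta$.
\item \emph{Proper $q$-colourings with prescribed class sizes.} Kuchukova, Perkins and Povill~\cite{KPP} sample equitable colourings approximately in time $O(n^{(q+1)/2}\log n)$, for fixed $\eps$ and $q\ge2\Delta$. For $q\ge 2\Delta+1$ they allow the class sizes to deviate from $n/q$ by a small multiple of $n$, in time $O(n^q\log n)$.
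\item \emph{The Ising model with exactly $k$ plus spins.} Here $\sigma\in\{\pm1\}^V$ receives a factor $e^\beta$, $\beta\ge0$, for each edge whose ends agree. Let $\beta_c=\log(\Delta/(\Delta-2))$, and let $\eta_c$ be the magnetization of the zero-field plus measure on the infinite $\Delta$-regular tree. Carlson, Davies, Kolla and Perkins~\cite{CDKP} gave polynomial-time approximate samplers for $\beta<\beta_c$ and for magnetizations above $\eta_c$ in absolute value. They showed that approximate counting is hard below $\eta_c$, and suggested a near-linear running time as a goal for future work.
\end{enumerate}
\end{example}

To our knowledge, no exact sampler with near-linear running time was known for any of these problems in the stated ranges. Rapidly mixing Markov chains can be converted into exact samplers, but with a polynomial overhead~\cite{GLMP}. For the \emph{unconditioned} hard-core model, exact samplers with linear expected time throughout the uniqueness regime have been found recently~\cite{LWYZ,PMS}. Combined with rejection they give time $O(n^{3/2})$ for independent sets of a given size.

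Independent sets already show what stands in the way. There is no family of independent variables to condition on. Such a family can be created by freezing most of a configuration and resampling some scattered vertices. This device goes back to the local limit theorems of Dobrushin and Tirozzi~\cite{DT}, and it underlies the sampler of~\cite{JPSS}, which is the closest predecessor of ours. However, the number of vertices that are actually free to change depends on the configuration. An approximate sampler may discard the outcomes with too few of them, whereas an exact one has to compensate for doing so. Further, for large $\Delta$ a fixed scattered set contains too small a part of the fluctuations of $X$. Finally, $\theta$ has to be located to within $O(k^{-1/2})$, and a binary search with full samples would cost a logarithmic factor.

In this article we choose the scattered set at random, depending on the configuration. We discard it when it is too small, and we cancel the bias exactly with a Bernoulli factory. The parameter $\theta$ is found by stochastic approximation from samples of single spins. Neither a local central limit theorem for the Gibbs distribution nor a zero-free region is needed.

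\subsection{Main result: linear-time sampling at fixed size}

Running times refer to the real RAM that is customary in random generation. Arithmetic operations, comparisons, rounding, $\exp$, $\log$, memory accesses and the generation of a uniform number in $[0,1]$ take one step each. The memory is initially zero, and graphs are given by adjacency arrays. We do not consider bit complexity, and we make no attempt to optimize constants.

\begin{theorem}\label{thm:main}
Let $G$ be a graph with $n$ vertices and maximum degree at most $\Delta\ge3$, and let $\delta\in(0,1)$. Each of the following can be sampled exactly.
\begin{enumerate}
\item A uniform independent set of size $k$, for $1\le k\le(1-\delta)\alpha_c(\Delta)n$, in expected time $O_\delta(\Delta k)$.
\item A uniform matching of size $k$, for $1\le k\le(1-\delta)\nu(G)$, in expected time $O_{\Delta,\delta}(n)$.
\item A uniform proper $q$-colouring with class sizes $n_1,\dots,n_q$, provided that one exists and $|n_i-n/q|\le\max\{1,\kappa n\}$ for all $i$, in expected time $O_{q,\Delta}(n)$. Here $\kappa=\kappa(q,\Delta)>0$, and we assume that $q\ge11\Delta/6$, or that $\Delta\ge125$ and $q\ge1.809\Delta$.
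\item The Ising model with exactly $k$ plus spins, for $\delta n\le k\le(1-\delta)n$, in expected time $O_{\Delta,\beta,\delta}(n)$. Here we assume that $\beta<\beta_c$ or $|2k/n-1|\ge\eta_c+\delta$.
\end{enumerate}
\end{theorem}

Parts (1) and (4) reach the known hardness thresholds up to the slack $\delta$. The bound in (1) is optimal in both $k$ and $\Delta$, see Remark~\ref{rem:lower}. It is $O_\delta(n)$ even if $G$ has many more than $n$ edges. Part (3) includes equitable colourings. It removes the dependence of the exponent on $q$ and needs fewer colours than~\cite{KPP}.

All four parts follow from one reduction, for which we return to the abstract setting. We write $m(\theta)$ for the mean of $X$ under $\mu_\theta$ and $|\cdot|$ for the Euclidean norm.

A \emph{cube} $Q$ consists of a basis $b_1,\dots,b_d$ of the lattice $\Z^d$, integers $N_1,\dots,N_d\ge0$, and an injective map $x\mapsto Q(x)$ from $\{0,1\}^{N_1}\times\dots\times\{0,1\}^{N_d}$ to $\Omega$ such that
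\begin{equation}\label{eq:cube}
 X(Q(x))=X(Q(0))+\sum_{i=1}^d \|x_i\|_1\, b_i ,\qquad x=(x_1,\dots,x_d).
\end{equation}
Thus a cube is a collection of switches that can be operated independently, and $N_i$ of them increase the size by $b_i$. We write $\sigma\in Q$ if $\sigma$ is in the image of the map. A \emph{cube generator} for $\mu_\theta$ is a random procedure that, given $\sigma$, returns a cube $Q\ni\sigma$ with some probability $K_\theta(\sigma,Q)$, where
\begin{equation}\label{eq:balance}
 \mu_\theta(\sigma)K_\theta(\sigma,Q)=\mu_\theta(\sigma')K_\theta(\sigma',Q)\qquad\text{for all }\sigma,\sigma'\in Q.
\end{equation}
The cost of a call is understood to be at least $N_1+\dots+N_d$. It includes the evaluation of $X(Q(0))$ and the construction of one configuration $Q(x)$ of our choice.

\begin{definition}\label{def:pliable}
Suppose that a constant $C\ge2$, an integer $s$, a number $T\ge s$ and a compact box $\Theta\subset\R^d$ are given. We call $(\Omega,w,X,k)$ \emph{pliable} if the following conditions hold, the last three of them for all $\theta\in\Theta$.
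\begin{enumerate}[label=(\Alph*)]
\item\label{A} `Reachability': there is a $\theta^*\in\Theta$, not necessarily known, with $m(\theta^*)=k$.
\item\label{B} `Normal fluctuations': $\E|X-m(\theta)|^2\le Cs$ under $\mu_\theta$.
\item\label{C} `Boltzmann samplers': $\mu_\theta$ can be sampled exactly in expected time at most $T$. A random vector $Y$ with $\E Y=(m(\theta)-k)/s$ and $|Y|\le C$ can be generated in expected time at most $T/s$.
\item\label{D} `Flexibility': there is a cube generator for $\mu_\theta$ whose basis vectors have entries of absolute value at most $C$. If its input has law $\mu_\theta$, or is any fixed $\sigma$ with $X(\sigma)=k$, then its expected cost is at most $T$, and with probability at least $1/C$ the cube is \emph{large}, meaning that $N_i\ge s/C$ for all $i$.
\end{enumerate}
\end{definition}

The number $s$ is the order of the variance, and $T$ is the cost of one unconditioned sample. Note that~\ref{D} asks for large cubes with constant probability only.

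\begin{theorem}\label{thm:reduction}
For all $d$ and $C$ there is an $s_0$ such that the following holds. If $(\Omega,w,X,k)$ is pliable and $s\ge s_0$, then configurations of size $k$ exist, and Algorithm~\ref{alg:main} samples exactly from $\pi_k$ in expected time $O_{d,C}(T)$.
\end{theorem}

\subsection{Plan of the paper}
Section~\ref{sec:sampler} describes the sampler. Section~\ref{sec:prelim} states the results that we use from the literature. Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:proofs}. In Section~\ref{sec:appl} we verify pliability in the four cases of Theorem~\ref{thm:main}. Along the way we obtain a general result for spin systems, Theorem~\ref{thm:spin}.

\section{The Sampler}\label{sec:sampler}

Throughout this section the instance is pliable. For a cube $Q$ let $r_1,\dots,r_d$ be the unique integers with $k=X(Q(0))+\sum_i r_ib_i$. By~\eqref{eq:cube}, the fraction of configurations in $Q$ that have size $k$ is
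\[
 h(Q)=\prod_{i=1}^d 2^{-N_i}\binom{N_i}{r_i},
\]
which is zero unless $0\le r_i\le N_i$ for all $i$. Since $2^{-N}\binom Nr\le N^{-1/2}$, every large cube satisfies $(s/C)^{d/2}h(Q)\le1$. Let $g_\theta(\sigma)$ be the probability that the generator returns a large cube on input $\sigma$.

\begin{algo}[Exact sample from $\pi_k$]\label{alg:main}
Repeat the following round until it returns a configuration.
\begin{enumerate}
\item Obtain $\theta\in\Theta$ from Algorithm~\ref{alg:tune}.
\item Sample $\sigma$ from $\mu_\theta$ and then $Q$ from $K_\theta(\sigma,\cdot)$. Abandon the round if $Q$ is not large.
\item Continue with probability $(s/C)^{d/2}h(Q)$, and abandon the round otherwise.
\item Choose $x$ uniformly subject to $\|x_i\|_1=r_i$ for all $i$, and put $\sigma'=Q(x)$.
\item Return $\sigma'$ with probability $1/(2Cg_\theta(\sigma'))$, using Algorithm~\ref{alg:divide}. Abandon the round otherwise.
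\end{enumerate}
\end{algo}

Steps 3 and 4 are a divide-and-conquer step in the sense of~\cite{AD}. Step 5 compensates for the cubes that were discarded in Step 2. The number $g_\theta(\sigma')$ is never computed. It is enough that we can flip a coin with this bias, by calling the generator on $\sigma'$.

\begin{algo}[A coin with bias $1/(2Cg)$ from a coin with unknown bias $g\ge1/C$]\label{alg:divide}
Put $a=1-1/(2C)$.
\begin{enumerate}
\item Draw $J$ with $\Pr(J=j)=(1-a)a^j$ for $j\ge0$.
\item Use Lemma~\ref{lem:huber} to flip $J$ independent coins with bias $(1-g)/a$. Report heads if all of them show heads.
\end{enumerate}
\end{algo}

Lemma~\ref{lem:huber} applies because $(1-g)/a\le(1-1/C)/a\le a$. The probability of heads is $(1-a)\sum_{j\ge0}(1-g)^j=1/(2Cg)$, and the expected number of flips and of other steps is $O_C(1)$.

The parameter is chosen by the method of Robbins and Monro~\cite{RM}. Put $c_0=(dC)^{-2d}/4$.

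\begin{algo}[Tuning]\label{alg:tune}
Start from any $\theta_2\in\Theta$. For $t=2,\dots,s$, generate the vector $Y_t$ of Condition~\ref{C} with parameter $\theta_t$, and let $\theta_{t+1}$ be the point of $\Theta$ closest to $\theta_t-2Y_t/(c_0t)$. Return $\theta_{s+1}$.
\end{algo}

The analysis rests on three lemmas. The first shows that an inaccurate $\theta$ can affect the running time but not the distribution of the output.

\begin{lemma}\label{lem:exact}
Let $\theta\in\Theta$ and $X(\sigma')=k$. Given that Step 1 produces $\theta$, a round of Algorithm~\ref{alg:main} returns $\sigma'$ with probability $(2C)^{-1}(s/C)^{d/2}\mu_\theta(\sigma')$.
\end{lemma}

\begin{lemma}\label{lem:tune}
There is an $A=A(d,C)$ such that for $s\ge2$ the output $\theta$ of Algorithm~\ref{alg:tune} satisfies $|m(\theta)-k|\le A\sqrt s$ with probability at least $1/2$.
\end{lemma}

\begin{lemma}\label{lem:hit}
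For every $A$ there are $c_1>0$ and $s_0$, depending only on $A,d,C$, such that $\mu_\theta(X=k)\ge c_1s^{-d/2}$ whenever $s\ge s_0$, $\theta\in\Theta$ and $|m(\theta)-k|\le A\sqrt s$.
\end{lemma}

\section{Preliminaries}\label{sec:prelim}

\subsection{Bernoulli factories}

\begin{lemma}[Huber~\cite{Hub}]\label{lem:huber}
Let $B>1$ and $\eps\in(0,1)$ be known. From independent flips of a coin with unknown bias $p\le(1-\eps)/B$ one can produce a flip with bias exactly $Bp$, using at most $9.5B/\eps$ flips in expectation.
\end{lemma}

In our model Huber's procedure needs a bounded number of further steps per flip.

\subsection{Spin systems}

A \emph{$(q,\Delta,M)$-system} lives on a graph $G=(V,E)$ with $n$ vertices and maximum degree at most $\Delta$. It gives $\sigma\in[q]^V$ the weight $w(\sigma)=\prod_K\psi_K(\sigma|_K)$. The product runs over the cliques $K$ of $G$, and each factor $\psi_K$ is given by a table with values in $\{0\}\cup[1/M,M]$. We let $\Omega$ be the set of configurations of positive weight. We put $d=q-1$ and $X(\sigma)=\sum_v e_{\sigma_v}$, where $e_1,\dots,e_d$ are the unit vectors and $e_q=0$. So $X$ records the number of vertices with each spin. We write $\mu=\mu_0$, and $N(v)$ and $N[v]$ for the open and closed neighbourhood of $v$.

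A \emph{pinning} $\tau$ assigns spins to some vertices, and the others are \emph{free}. It is \emph{feasible} if it extends to an element of $\Omega$. In that case $\mu^\tau$ is the conditional distribution and $\mu^\tau_v$ is its marginal at $v$. A spin $a$ is \emph{admissible} at a free vertex $v$ if $\tau\cup\{v\mapsto a\}$ is feasible. We use two structural properties.
\begin{itemize}
\item The system is \emph{permissive} if a pinning is feasible as soon as no factor supported on the pinned vertices vanishes.
\item The system is \emph{locally connected} if, from every $\sigma\in\Omega$, every vertex $v$ can be given any spin by successive changes of single spins in $N[v]$, without leaving $\Omega$.
\end{itemize}
Systems with positive factors have both properties, and so do independent sets. The same holds for proper colourings with $q\ge\Delta+2$: to give $v$ the colour $a$, first recolour the neighbours of colour $a$ one at a time.

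In a permissive system, the admissible spins at $v$ are determined by the pins in $N(v)$. Each of them has conditional probability at least some $\gamma=\gamma(q,\Delta,M)>0$ under $\mu$. Indeed, it remains admissible after any feasible pinning of the vertices outside $N[v]$, and then only boundedly many configurations of comparable weights are left.

We say that \emph{influences decay} if for all feasible $\tau$, free $v$, admissible $a,a'$ and $R\ge1$,
\begin{equation}\label{eq:decay}
 \sum_{u:\ \mathrm{dist}(u,v)=R}\dtv\big(\mu_u^{\tau,v\mapsto a},\mu_u^{\tau,v\mapsto a'}\big)\le Me^{-R/M}.
\end{equation}
Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ} prove that this follows from coupling independence for permissive pairwise systems, and they establish coupling independence for colourings. We need the combination of these two results.

\begin{lemma}[\cite{CFGZZ}]\label{lem:col}
Let $\Delta\ge3$ and $q\ge11\Delta/6$, or $\Delta\ge125$ and $q\ge1.809\Delta$. Then uniform proper $q$-colourings of graphs of maximum degree at most $\Delta$ satisfy~\eqref{eq:decay} for some $M=M(q,\Delta)$.
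\end{lemma}

For the Ising model we let $X$ count the plus spins. The following is a consequence of the extremal theorem of Carlson, Davies, Kolla and Perkins.

\begin{lemma}[{\cite[Thm.~3 and the discussion following it]{CDKP}}]\label{lem:extremal}
Fix $\Delta\ge3$ and $\beta\ge0$. As $\theta\downarrow0$, the supremum of $2m(\theta)/n-1$ over all graphs of maximum degree at most $\Delta$ tends to $\eta_c$.
\end{lemma}

\subsection{Local samplers}

A \emph{local sampler} receives a vertex $v$ and returns a spin with law exactly $\mu_v^\tau$. It learns about the feasible pinning $\tau$ only by probing one vertex at a time, at unit cost. Its \emph{cost} is the maximum of its expected running time over $v$ and $\tau$. By pinning each answer before asking the next query we can sample any $j$ spins jointly, at $O(j)$ times this cost. The \emph{hard-core model} with activity $\lambda=e^\theta$ is the distribution $\mu_\theta$ on independent sets $I$ with $w=1$ and $X(I)=|I|$.

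\begin{theorem}[Liu, Wang, Yin and Zhou {\cite[Thms.~1.3 and~1.4]{LWYZ}}]\label{thm:LWYZ}
On graphs of maximum degree at most $\Delta\ge3$, the hard-core model with $\lambda\le(1-\delta)\lambda_c(\Delta)$ has a local sampler of cost $O_\delta(1)$. The Ising model with $0\le\beta<\beta_c$ has a local sampler of cost $O_{\Delta,\beta}(1)$, uniformly over all external fields.
\end{theorem}

It is observed in~\cite{LWYZ} that a local sampler has to probe influential vertices. This yields the variance bounds that we need.

\begin{lemma}\label{lem:var}
Suppose that there is a local sampler of cost $L$. Then the number of vertices with spin $a$ has variance at most $(1+L)\,n\max_u\mu_u(a)$.
\end{lemma}

\begin{proof}
Let $u\ne v$ with $\mu_u(a)>0$. Run the sampler at $v$ under the empty pinning and under $\{u\mapsto a\}$, with the same random numbers. The runs agree unless the first one probes $u$, which happens with some probability $P_v(u)$. Hence the covariance $\mu_u(a)(\mu_v^{u\mapsto a}(a)-\mu_v(a))$ of the two indicators is at most $\mu_u(a)P_v(u)$. It remains to sum over $u$ and $v$, using $\sum_uP_v(u)\le L$.
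\end{proof}

\section{Proofs}\label{sec:proofs}

In this section implicit constants depend only on $d$ and $C$, and in the proof of Lemma~\ref{lem:hit} also on $A$. Let $\sigma$ have law $\mu_\theta$ and let $Q$ be generated from it. By~\eqref{eq:balance}, $\sigma$ is uniform on $Q$ conditionally on $Q$. So, given $Q$, the vector $X(\sigma)-X(Q(0))$ is distributed as $\sum_iB_ib_i$ with independent $B_i\sim\mathrm{Bin}(N_i,1/2)$. The law of total covariance yields
\begin{equation}\label{eq:totalcov}
 \Cov_\theta(X)\succeq\frac14\,\E\Big[\sum_{i=1}^dN_i\,b_ib_i^{\mathsf T}\Big].
\end{equation}
The matrix with columns $b_1,\dots,b_d$ has determinant $\pm1$ and operator norm at most $dC$. Its singular values are therefore at least $(dC)^{1-d}$. Since $Q$ is large with probability at least $1/C$, we obtain
\begin{equation}\label{eq:convex}
 \Cov_\theta(X)\succeq \frac{s}{4C^2}(dC)^{2-2d}\,\mathrm{Id}\succeq c_0s\,\mathrm{Id},\qquad\theta\in\Theta.
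\end{equation}
This inequality uses only Condition~\ref{D}. Recall also that $m=\nabla\log Z$, and that the Jacobian of $m$ is $\Cov_\theta(X)$.

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Let $Q\ni\sigma'$ be a large cube, and let $|Q|$ be the number of its configurations. By~\eqref{eq:balance}, Step 2 produces $Q$ with probability $|Q|\mu_\theta(\sigma')K_\theta(\sigma',Q)$. Step 3 is passed with probability $(s/C)^{d/2}h(Q)$. Step 4 selects $\sigma'$ with probability $1/(|Q|h(Q))$. Multiplying and summing over all large cubes that contain $\sigma'$, we see that Step 5 is entered with $\sigma'$ with probability
\[
 (s/C)^{d/2}\mu_\theta(\sigma')\sum_{Q\text{ large}}K_\theta(\sigma',Q)=(s/C)^{d/2}\mu_\theta(\sigma')\,g_\theta(\sigma').
\]
We have $g_\theta(\sigma')\ge1/C$ by~\ref{D}. So Algorithm~\ref{alg:divide} applies, and it multiplies this probability by $1/(2Cg_\theta(\sigma'))$.
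\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tune}]
Integrating~\eqref{eq:convex} along the segment from $\theta^*$ to $\theta\in\Theta$ gives
\[
 \langle\theta-\theta^*,m(\theta)-k\rangle\ge c_0s|\theta-\theta^*|^2 .
\]
Put $D_t=\E|\theta_t-\theta^*|^2$ and $D=4C^2/c_0^2$. Projection onto $\Theta$ does not increase the distance to $\theta^*$. Expanding the square and using~\ref{C}, we get
\[
 D_{t+1}\le D_t-\frac{4}{c_0t}\,\E\Big\langle\theta_t-\theta^*,\frac{m(\theta_t)-k}{s}\Big\rangle+\frac{D}{t^2}
 \le\Big(1-\frac2t\Big)D_t+\frac D{t^2}.
\]
For $t=2$ this reads $D_3\le D/4$. Since $(1-2/t)/t+1/t^2\le1/(t+1)$, induction shows that $D_t\le D/t$ for all $t\ge3$. By Markov's inequality, $|\theta_{s+1}-\theta^*|\le\sqrt{2D/s}$ with probability at least $1/2$. By~\ref{B} the map $m$ is $Cs$-Lipschitz on $\Theta$, so we may take $A=C\sqrt{2D}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
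We have $\mu_\theta(X=k)=\E h(Q)$. Let
\[
 \bar X=\E[X(\sigma)\mid Q]=X(Q(0))+\frac12\sum_iN_ib_i .
\]
Condition~\ref{B} and Jensen's inequality give $\E|\bar X-m(\theta)|^2\le Cs$. Taking traces in~\eqref{eq:totalcov} and using $|b_i|\ge1$ gives $\E\sum_iN_i\le4Cs$. By Markov's inequality, each of the events $|\bar X-m(\theta)|>2C\sqrt s$ and $\sum_iN_i>16C^2s$ has probability at most $1/(4C)$.

Thus, with probability at least $1/(2C)$, the cube is large and neither event occurs. In that case $s/C\le N_i\le16C^2s$ for all $i$, and
\[
 \Big|\sum_i(r_i-N_i/2)\,b_i\Big|=|k-\bar X|\le(A+2C)\sqrt s .
\]
The bound on the singular values now shows that $|r_i-N_i/2|=O(\sqrt{N_i})$ for all $i$. By the de Moivre--Laplace theorem, each factor of $h(Q)$ is then at least a positive constant times $s^{-1/2}$, provided that $s$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
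By the three lemmas, a round succeeds with probability at least $c_1/(4C^{1+d/2})$ when $s\ge s_0$. In particular there are configurations of size $k$. By Lemma~\ref{lem:exact}, the probability that a round returns a given $\sigma'$ of size $k$ is
\[
 (2C)^{-1}(s/C)^{d/2}\;\E\big[e^{\langle\theta,k\rangle}/Z(\theta)\big]\;w(\sigma'),
\]
where the expectation is over the output of Step 1. This is proportional to $w(\sigma')$. The rounds are independent and identically distributed, so the output has law $\pi_k$.

Step 1 takes expected time $O(s+T)=O(T)$, and so does Step 2. Steps 3 and 4 need $O(1+\sum_iN_i)$ operations and the construction of $Q(x)$, which is covered by the cost of the generator. Step 5 calls the generator $O(1)$ times in expectation, always on a configuration of size $k$. The decision to make a call depends only on the past, so Wald's identity bounds the expected cost of Step 5 by $O(T)$. Applying Wald's identity once more, to the rounds, completes the proof.
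\end{proof}

\section{Main Applications}\label{sec:appl}

We treat independent sets first, with a cube generator that is insensitive to the degrees. The other three parts of Theorem~\ref{thm:main} share a generator that works for all locally connected systems of bounded degree.

\subsection{Independent sets}

In this subsection constants depend only on $\delta$. We write $\lambda_c=\lambda_c(\Delta)$ and $\alpha_c=\alpha_c(\Delta)$. Since $(1+1/j)^{j+1}\le4$ for $j\ge1$, we have $(\Delta+1)\lambda_c\le4(\Delta+1)/(\Delta-2)\le16$. Hence $1-(\Delta+1)\alpha_c\ge1/17$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Suppose first that $k$ is bounded by a constant. Then we draw $k$ independent uniform vertices until they are distinct and pairwise non-adjacent. An attempt takes time $O(\Delta k)$ and succeeds with probability at least $(1-(\Delta+1)k/n)^k\ge17^{-k}$.

From now on $k$ is large. Put $\alpha=k/n$ and $\lambda_+=\alpha/(1-(\Delta+1)\alpha)$. From $\alpha\le(1-\delta)\alpha_c$ we get
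\[
 \lambda_+\le(1-\delta)\lambda_c\qquad\text{and}\qquad\lambda_+\le17\alpha .
\]
We show that the hard-core model is pliable with $\Theta=[\log\alpha,\log\lambda_+]$, $s=k$ and $T=O(\Delta k)$. Throughout, $\lambda=e^\theta\in[\alpha,\lambda_+]$, so the local sampler of Theorem~\ref{thm:LWYZ} is available. Independent sets are stored as lists.

\emph{Conditions~\ref{A} and~\ref{B}.} We have $\Pr(v\in I)=\lambda\Pr(N[v]\cap I=\emptyset)$. The number of $v$ with $N[v]\cap I=\emptyset$ lies between $n-(\Delta+1)|I|$ and $n$. Summing over $v$ gives the bounds used in~\cite{DP},
\begin{equation}\label{eq:occ}
 \frac{\lambda n}{1+(\Delta+1)\lambda}\le m(\theta)\le\lambda n .
\end{equation}
So $m\le k$ at the left end of $\Theta$ and $m\ge k$ at the right end, and~\ref{A} follows by continuity. Lemma~\ref{lem:var} gives $\Var|I|=O(\lambda n)=O(k)$, which is~\ref{B}.

\emph{Condition~\ref{C}.} For every feasible pinning $\tau$ and every free vertex $v$,
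\begin{equation}\label{eq:hc}
 \mu_\theta^\tau(v\in I)=\frac{\lambda}{1+\lambda}\,\mu_\theta^\tau\big(N(v)\cap I=\emptyset\big).
\end{equation}
A coin whose bias is the last probability can be flipped in expected time $O(\Delta)$: we sample the neighbours of $v$ with the local sampler, and then erase these temporary pins. We obtain $Y$ by flipping this coin for a uniform vertex $v$ and the empty pinning, multiplying the outcome by $\lambda n/((1+\lambda)k)\le17$, and subtracting $1$.

To sample $I$, number the vertices and declare each of them a candidate independently with probability $\lambda/(1+\lambda)$. The candidates are listed in increasing order in expected time $O(k)$, by generating the geometric gaps between them. A candidate $v$ is added to $I$ if the coin above shows heads, where $\tau$ pins all earlier vertices to their current states. A probe of $\tau$ is answered in constant time from the index of the vertex and a table of the occupied vertices. By~\eqref{eq:hc} and the chain rule, the result has law $\mu_\theta$. The expected time is $O(\Delta k)$.

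\emph{Condition~\ref{D}.} Let $\eps=1/32$. Given $I$, mark each vertex of $I$ with probability $\eps$ and each other vertex with probability $\eps\lambda$, all independently. Let $S$ be the set of marked vertices, and put
\[
 W=\{v\in S:\ N(v)\cap(S\cup I)=\emptyset\}.
\]
The sets $(I\setminus W)\cup U$ with $U\subseteq W$ are independent. They form a cube with $b_1=1$ and $N_1=|W|$. Using geometric gaps again, we find it in expected time $O(\Delta(|I|+k))$.

Let $I'$ be another member of this cube. Then $S\cup I'=S\cup I$, so the same marks lead from $I'$ to the same cube. In the product $\lambda^{|I|}\Pr(S\mid I)$, a vertex of $W$ contributes the factor $\eps\lambda$ whether it is occupied or not. This product is therefore the same for $I$ and $I'$. Summing over $S$ proves~\eqref{eq:balance}.

A vertex $v\in I$ has no neighbour in $I$. So it lies in $W$ with probability at least $\eps(1-\eps\lambda\Delta)\ge\eps/2$. As $|W\cap I|\le|I|$, it follows that
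\[
 \Pr\big(|W|\ge\eps|I|/4\ \big|\ I\big)\ge\eps/4 .
\]
This settles inputs of size $k$. If $I$ has law $\mu_\theta$, then $\E|I|\ge k/17$ by~\eqref{eq:occ}. By~\ref{B} and Chebyshev's inequality, $|I|\ge k/34$ with probability at least $1/2$ for large $k$. Hence~\ref{D} holds, and Theorem~\ref{thm:reduction} applies.
\end{proof}

\begin{remark}\label{rem:lower}
Let $G$ be a disjoint union of cliques on $\Delta+1$ vertices. Any algorithm that almost surely outputs an independent set of size $k$, on all inputs allowed in Theorem~\ref{thm:main}(1), reads at least $(k-1)\Delta$ entries of the adjacency arrays of $G$. Otherwise, with positive probability, two output vertices $u,v$ have incident edges $uu'$ and $vv'$ that were not seen from either end. Replace these edges by $uv$ and $u'v'$. On the resulting $\Delta$-regular graph the same run occurs with positive probability, and its output is not independent.
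\end{remark}

\subsection{Spin systems of bounded degree}

In this subsection $s=n$, $T=O(n)$ and $\Delta\ge2$. Constants depend on $q,\Delta,M$ and on a bound for $|\theta|$.

\begin{lemma}\label{lem:blocks}
A locally connected $(q,\Delta,M)$-system satisfies~\ref{D} on every bounded box $\Theta$, for all $k$ and all sufficiently large $n$.
\end{lemma}

\begin{proof}
Choose greedily at least $n/(\Delta+1)^3$ vertices with pairwise distances at least $4$, and call their closed neighbourhoods \emph{blocks}. Distinct blocks are disjoint and non-adjacent. Let $\mathcal B$ be the finite set of ordered bases of $\Z^d$ whose entries have absolute value at most $\Delta+1$.

Given $\sigma$, the generator first draws $(b_1,\dots,b_d)\in\mathcal B$ uniformly. For each block $B$, independently, it then draws a uniform direction $i\in[d]$ and a uniform ordered pair $(\xi,\xi')$ of assignments to $B$. Suppose that $\sum_{v\in B}(e_{\xi'_v}-e_{\xi_v})=b_i$ and that $\sigma|_B\in\{\xi,\xi'\}$. Let $\sigma^B$ arise from $\sigma$ by exchanging $\xi$ and $\xi'$ on $B$. Then $B$ becomes a switch of direction $i$, with positions $\xi$ and $\xi'$, with probability
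\[
 \min\{1,\ \mu_\theta(\sigma^B)/\mu_\theta(\sigma)\},
\]
where $\mu_\theta$ is zero outside $\Omega$. In all other cases $B$ does not become a switch. No factor meets two blocks, so the switches form a cube. The cost is $O(n)$.

To check~\eqref{eq:balance}, fix the basis, all directions and pairs, and the set of switches. Consider the probability of these choices given $\sigma$, multiplied by $\mu_\theta(\sigma)$. Operating a switch $B$ leaves $\mu_\theta(\sigma)\min\{1,\mu_\theta(\sigma^B)/\mu_\theta(\sigma)\}$ unchanged, and it does not affect the probabilities that belong to other blocks. So the product is constant on the cube, and the same choices lead from every member to the same cube. Summing over the choices gives~\eqref{eq:balance}.

It remains to show that the cube is large with constant probability, for every fixed $\sigma\in\Omega$. Call a vector \emph{attainable} in the block $B=N[v]$ if it equals $X(\sigma')-X(\sigma)$ for some $\sigma'\in\Omega$ that agrees with $\sigma$ outside $B$. We claim that some basis in $\mathcal B$ consists of attainable vectors.

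For a partition $P$ of $[q]$, let $\Lambda(P)$ be the lattice generated by all $e_a-e_{a'}$ with $a,a'$ in a common part. We construct partitions $P_t$ with $q-t$ parts and attainable vectors $b_1,\dots,b_t$ that generate $\Lambda(P_t)$. We start with the partition $P_0$ into singletons. Let $t<d$. By local connectivity, there is a sequence of single changes in $B$ that gives $v$ a spin outside the part of $P_t$ containing $\sigma_v$. Stop this sequence after the first change that moves a vertex between different parts, say from spin $a$ to spin $a'$. The total change $b_{t+1}$ of $X$ is attainable and lies in $e_{a'}-e_a+\Lambda(P_t)$. Merging the parts of $a$ and $a'$ gives $P_{t+1}$. Finally $\Lambda(P_d)=\Z^d$, so $b_1,\dots,b_d$ is a basis. Its entries are bounded by $|B|\le\Delta+1$, which proves the claim.

By the pigeonhole principle, one basis consists of attainable vectors in at least a fraction $1/|\mathcal B|$ of the blocks. The generator draws it with probability $1/|\mathcal B|$. If it does, then for each $i$ each of these blocks becomes a switch of direction $i$ with probability bounded away from zero, independently over the blocks. By Chebyshev's inequality and a union bound, all $N_i$ then exceed a positive constant times $n$ with probability at least $1/2$, provided that $n$ is large.
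\end{proof}

A local sampler of bounded cost for $\mu_\theta$ implies~\ref{B} by Lemma~\ref{lem:var}. It also implies~\ref{C}: we sample all spins in turn, and we take $Y=e_{\sigma_v}-k/n$ for a uniform vertex $v$. For coupling independent systems with strictly positive rational weights, a local sampler is provided by~\cite[Thm.~1.2]{LWYZ}. We need hard constraints, real weights and stability under small fields, so we prove a suitable version. The idea of revealing a sphere in random order is taken from~\cite{CLMM,CFGZZ,LWYZ}, and that of recursively correcting a local approximation from~\cite{AJ,LWYZ}.

\begin{lemma}\label{lem:local}
There is a $\rho=\rho(q,\Delta,M)>0$ with the following property. If a permissive $(q,\Delta,M)$-system satisfies~\eqref{eq:decay}, then $\mu_\theta$ has a local sampler of cost $O(1)$ for all $\theta\in[-\rho,\rho]^d$.
\end{lemma}

\begin{proof}
An \emph{entry} is a triple $x=(\tau,v,a)$ with $\tau$ feasible, $v$ free and $a$ admissible. A \emph{forecast} $y$ is a non-negative function on the entries such that each $y(\tau,v,\cdot)$ sums to one. The conditional marginals of $\mu_\theta$ form a forecast $p_\theta$, and we put $p=p_0$. For each $(\tau,v)$ we use the normalization to eliminate the entry with the smallest admissible spin. The remaining entries serve as coordinates, and $\|\cdot\|$ is the maximum norm in these coordinates.

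\emph{First step: a contracting recursion.} Let $R\ge2$. Given an entry $x=(\tau,v,a)$ and a forecast $y$, list the $L\le\Delta^R$ free vertices at distance $R$ from $v$ in uniformly random order $u_1,\dots,u_L$. Put $\tau_0=\tau$, and obtain $\tau_{j+1}$ from $\tau_j$ by pinning $u_{j+1}$ to a spin drawn from $y(\tau_j,u_{j+1},\cdot)$. These pins do not change the admissible spins at $v$. Define
\[
 \Phi_\theta(y)(x)=\E\,p_\theta(\tau_L,v,a).
\]
Then $\Phi_\theta$ maps forecasts to forecasts and fixes $p_\theta$. We claim that, for a suitable constant $R$,
\begin{equation}\label{eq:contract}
 |\Phi_0(y)(x)-p(x)|\le\|y-p\|/8\qquad\text{for all }x\text{ and }y.
\end{equation}
Let $H_j=\E\,p(\tau_j,v,a)$, so that $H_0=p(x)$ and $H_L=\Phi_0(y)(x)$. With $u=u_{j+1}$, put
\[
 F(c)=p(\tau_j\cup\{u\mapsto c\},v,a)-p(\tau_j,v,a)
\]
for the admissible spins $c$ at $u$. Since $\sum_cp(\tau_j,u,c)F(c)=0$, we have
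\[
 |H_{j+1}-H_j|=\Big|\E\sum_c(y-p)(\tau_j,u,c)\,F(c)\Big|\le2q\,\|y-p\|\;\E\max_c|F(c)| .
\]
By Bayes' rule and the lower bound $\gamma$ on admissible marginals,
\[
 |F(c)|=\frac{\mu_v^{\tau_j}(a)}{\mu_u^{\tau_j}(c)}\,\big|\mu_u^{\tau_j,v\mapsto a}(c)-\mu_u^{\tau_j}(c)\big|
 \le\frac1\gamma\sum_{a'}\mu_v^{\tau_j}(a')\,\dtv\big(\mu_u^{\tau_j,v\mapsto a},\mu_u^{\tau_j,v\mapsto a'}\big).
\]
Given $\tau_j$, the vertex $u$ is uniform among $L-j$ vertices at distance $R$ from $v$. So~\eqref{eq:decay} yields $\E\max_c|F(c)|\le Me^{-R/M}/(\gamma(L-j))$. Summing over $j$, we bound the left side of~\eqref{eq:contract} by
\[
 2q\gamma^{-1}Me^{-R/M}(1+R\log\Delta)\,\|y-p\| .
\]
This proves the claim, and we fix $R$ accordingly.

\emph{Second step: an equation for the error.} The pinning $\tau_L$ covers the whole sphere of radius $R$, so $p_\theta(\tau_L,v,a)$ is determined by the ball of radius $R$. Hence $y\mapsto\Phi_\theta(y)(x)$ is a polynomial that can be written down in time $O(1)$. Its degree, its number of variables and its coefficients are $O(1)$. Its coefficients differ from those for $\theta=0$ by $O(\rho)$. Since $p$ is an interior point of the set of forecasts, \eqref{eq:contract} shows that the gradient of $\Phi_0(\cdot)(x)$ at $p$ has $\ell_1$-norm at most $1/8$.

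We now choose a small constant $\eta\le\gamma/2$, and afterwards a constant $\rho$ that is small in terms of $\eta$. Let $\hat p$ be the result of applying $\Phi_0$ a constant number of times to the uniform forecast. By~\eqref{eq:contract} we can ensure that $|\hat p(x)-p(x)|\le\eta/16$ for all $x$, and each $\hat p(x)$ is computable in time $O(1)$. Moreover, \eqref{eq:contract} and $p_\theta=\Phi_\theta(p_\theta)$ give
\[
 |p_\theta(x)-p(x)|\le O(\rho)+\|p_\theta-p\|/8 ,
\]
so the left side is $O(\rho)\le\eta/16$ for all $x$. Therefore $z=(p_\theta-\hat p)/\eta$ takes values in $[-1,1]$. It satisfies $z(x)=\Psi_x(z)$ for every entry $x$, where $\Psi_x$ is the polynomial in the coordinates given by
\[
 \Psi_x(\zeta)=\big(\Phi_\theta(\hat p+\eta\zeta)(x)-\hat p(x)\big)/\eta .
\]
The constant term of $\Psi_x$ has absolute value at most $1/128+1/16+O(\rho/\eta)$. Its linear coefficients have $\ell_1$-norm at most $1/8+O(\eta+\rho)$, and all higher coefficients are $O(\eta)$. We can thus choose $\eta$ and $\rho$ so that the constant term is at most $1/2$ in absolute value and
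\begin{equation}\label{eq:subcrit}
 \sum_{\text{monomials of }\Psi_x}\text{degree}\cdot|\text{coefficient}|\le1/4 .
\end{equation}

\emph{Third step: sampling.} We define a recursive procedure with output $Z_x\in\{-1,0,1\}$. It selects each monomial of $\Psi_x$ with probability equal to the absolute value of its coefficient. With the remaining probability it returns $0$. If it selects a multiple of $\zeta(x_1)\cdots\zeta(x_j)$, where $j\ge0$ and repetitions are allowed, it returns the sign of the coefficient times the product of independent outputs $Z_{x_1},\dots,Z_{x_j}$. The $O(1)$ additional pins of a recursive call are written into a table and erased on return.

By~\eqref{eq:subcrit}, each call makes at most $1/4$ direct calls in expectation. So the procedure terminates in expected time $O(1)$. By independence, the means $\zeta(x)=\E Z_x$ satisfy $\zeta(x)=\Psi_x(\zeta)$. Again by~\eqref{eq:subcrit}, each $\Psi_x$ is $1/4$-Lipschitz on the unit ball of $\|\cdot\|$. It follows that $\E Z_x=z(x)$ for all $x$.

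To sample the spin at $v$, propose a uniform admissible spin $a$ and put $x=(\tau,v,a)$. Accept with probability $(\hat p(x)+\eta Z_x)/2$, which lies in $[0,1]$ because $\eta\le\gamma/2$. Its mean is $p_\theta(x)/2$. The first accepted spin therefore has the required law, and the expected number of proposals is at most $2q$.
\end{proof}

\begin{theorem}\label{thm:spin}
For all $q,\Delta,M$ there are $\kappa>0$ and $n_0$ such that the following holds. Consider a permissive, locally connected $(q,\Delta,M)$-system on $n\ge n_0$ vertices that satisfies~\eqref{eq:decay}. For every $k\in\Z^{q-1}$ with $|k-m(0)|\le\kappa n$, the distribution $\pi_k$ is well defined and can be sampled exactly in expected time $O(n)$.
\end{theorem}

\begin{proof}
Take $\Theta=[-\rho,\rho]^d$ and $\kappa\le1$. Lemmas~\ref{lem:blocks} and~\ref{lem:local} give~\ref{B}, \ref{C} and~\ref{D}, with a constant $C$ that does not depend on $\kappa$. By~\eqref{eq:convex}, the function $\varphi(\theta)=\log Z(\theta)-\langle\theta,k\rangle$ satisfies
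\[
 \varphi(\theta)-\varphi(0)\ge c_0n|\theta|^2/2-\kappa n|\theta|,\qquad\theta\in\Theta .
\]
If $\kappa<c_0\rho/2$, the right side is positive on the boundary of $\Theta$. Then $\varphi$ attains its minimum over $\Theta$ at an interior point $\theta^*$, where $m(\theta^*)=k$. This is~\ref{A}, and Theorem~\ref{thm:reduction} applies.
\end{proof}

\subsection{Colourings}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The assumptions imply $q\ge\Delta+2$, so proper colourings are permissive and locally connected. They satisfy~\eqref{eq:decay} by Lemma~\ref{lem:col}. By symmetry, every coordinate of $m(0)$ equals $n/q$. For large $n$ the claim is therefore Theorem~\ref{thm:spin}, with $\kappa$ divided by $\sqrt q$. For bounded $n$ we list all colourings.
\end{proof}

\subsection{Matchings}

We consider two distributions on sets $A\subseteq E$ of edges. The \emph{matching model} gives weight $t^{|A|}$ to each matching $A$. The \emph{parity model} gives weight $t^{|A|}h^{\odd(A)}$ to every $A\subseteq E$, where $0<h\le1$ and $\odd(A)$ is the number of vertices of odd degree in $A$. The second model will be needed for the Ising model.

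Both are permissive two-spin systems on the line graph of $G$. The first has factors on single edges and on pairs of adjacent edges, and the second has positive factors. The next proof follows the disagreement path arguments of van den Berg~\cite{vdB} and of Chen and Zhang~\cite{CZ}.

\begin{lemma}\label{lem:edge}
Let $\Delta$ be fixed, and let $t$ and $h$ range over compact subsets of $(0,\infty)$ and $(0,1]$. Then both models have local samplers of uniformly bounded cost.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local} it suffices to verify~\eqref{eq:decay}. In both models the weight has the form $t^{|A|}\prod_uf_u(\deg_Au)$, with $f_u=(1,1,0,0,\dots)$ or $f_u=(1,h,1,h,\dots)$. Pinning an edge amounts to deleting it and, if it is pinned to be present, \emph{shifting} the sequences at its two ends by one position. A shift turns $(1,1,0,\dots)$ into $(1,0,0,\dots)$, and it exchanges $(1,h,1,\dots)$ with $(h,1,h,\dots)$. In every system obtained by deletions and such shifts, removing an edge from $A$ multiplies the weight by at least $h^2/t$, where we put $h=1$ for matchings. So each edge is absent with probability at least $\gamma'=h^2/(h^2+t)$.

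Consider two such systems that differ only by a shift at one vertex $u$. Reveal the edges at $u$ one at a time, independently in the two systems, until an edge $uu'$ receives different values or no edge is left. In the first case the sequences at $u$ have become equal, and the remaining systems differ only by a shift at $u'$. We then continue from $u'$. In the second case the remaining systems have the same law, and we couple them identically. At each stage the second case has probability at least $\gamma'^{\,2\Delta}$. So the edges on which the two samples differ form a trail from $u$, whose length $L$ satisfies $\Pr(L\ge j)\le(1-\gamma'^{\,2\Delta})^j$.

Now fix a pinning and a free edge $e=uv$ at which both values are admissible. The two conditional systems differ by shifts at $u$ and at $v$. We compare each of them with the system that is shifted at $u$ only. A trail from $u$ or $v$ reaches distance $R$ from $e$ in the line graph only if $L\ge R$. By the triangle inequality, the left side of~\eqref{eq:decay} is at most the sum of $\E[L\one_{L\ge R}]$ over the two couplings. This decays exponentially in $R$.
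\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Matchings are the independent sets of the line graph, which has $|E|$ vertices and maximum degree at most $2\Delta$. We construct it in time $O(n)$. Put $\alpha_0=\alpha_c(2\Delta)/2$. If $k\le\alpha_0|E|$ we apply part (1), and if $|E|$ is bounded we list all matchings. Otherwise let $s=|E|$ and $\Theta=[\log\alpha_0,\theta_+]$, where $\theta_+=(2\Delta\log2)/\delta$. Lemmas~\ref{lem:blocks} and~\ref{lem:edge} give~\ref{B}, \ref{C} and~\ref{D}.

At the left end of $\Theta$ we have $m\le\alpha_0|E|\le k$. At the right end, the convexity of $\log Z$ gives
\[
 \theta_+m(\theta_+)\ge\log Z(\theta_+)-\log Z(0)\ge\theta_+\nu(G)-|E|\log2 .
\]
Since $\nu(G)\ge|E|/(2\Delta)$, it follows that $m(\theta_+)\ge(1-\delta)\nu(G)\ge k$. Hence~\ref{A} holds as well.
\end{proof}

\subsection{The Ising model at fixed magnetization}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
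We may assume that $n$ is large, and we take $s=n$. Condition~\ref{D} holds on every bounded interval by Lemma~\ref{lem:blocks}. Given all other spins, a spin is positive with probability at least $e^\theta/(e^\theta+e^{\beta\Delta})$. So $\theta_+=\beta\Delta+\log(1/\delta)$ satisfies $m(\theta_+)\ge(1-\delta)n$, and by symmetry $m(-\theta_+)\le\delta n$. For $\beta<\beta_c$ we take $\Theta=[-\theta_+,\theta_+]$. Then~\ref{A} holds, and Theorem~\ref{thm:LWYZ} gives~\ref{B} and~\ref{C}.

Now let $\beta\ge\beta_c$. By symmetry we may assume that $2k/n-1\ge\eta_c+\delta$. Lemma~\ref{lem:extremal} provides a constant $\theta_-\in(0,\theta_+)$ with $m(\theta_-)\le k$. Thus~\ref{A} holds for $\Theta=[\theta_-,\theta_+]$. By the GHS inequality~\cite{GHS}, $m$ is concave on $[0,\infty)$. Therefore
\[
 \Var_\theta X=m'(\theta)\le\frac{m(\theta)-m(0)}{\theta}\le\frac{n}{\theta_-},
\]
which is~\ref{B}.

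For~\ref{C} we use the high-temperature expansion, as in~\cite{JS}. Put $t=\tanh(\beta/2)$ and $h=\tanh(\theta/2)$. Up to a factor that does not depend on $\theta$,
\[
 Z(\theta)=\big(e^{\theta/2}\cosh(\theta/2)\big)^n\sum_{A\subseteq E}t^{|A|}h^{\odd(A)} .
\]
Taking the logarithmic derivative gives
\[
 \frac{m(\theta)}n=\frac{1+h}2+\frac{1-h^2}{2h}\cdot\frac{\E\odd(A)}n ,
\]
where $A$ follows the parity model. By Lemma~\ref{lem:edge} we can sample the parity of the degree of a uniform vertex in expected time $O(1)$. Since $h$ is bounded away from zero, this yields the variable $Y$.

Lemma~\ref{lem:edge} also lets us sample all of $A$ in expected time $O(n)$. We convert $A$ into spins by the couplings of Grimmett and Janson~\cite{GJ} and of Edwards and Sokal~\cite{ES}. Add a new vertex $o$ adjacent to all of $V$. Put $t_e=t$ for the old edges and $t_e=h$ for the new ones. Joining the odd vertices of $A$ to $o$ gives an even subgraph of the enlarged graph, drawn with probability proportional to the product of its $t_e$. Add every other edge $e$ independently with probability $t_e$, and call the result $\omega$. Give spin $+1$ to the component of $o$ in $\omega$, and independent uniform signs to the other components. All of this takes time $O(n)$.

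If $\omega$ has $c(\omega)$ components, then it has $2^{|\omega|-n-1+c(\omega)}$ even subgraphs. Hence
\[
 \Pr(\omega,\sigma)\ \propto\ \prod_{e=uv\in\omega}2t_e\one_{\sigma_u=\sigma_v}\prod_{e\notin\omega}(1-t_e).
\]
Summing over $\omega$ gives $\prod_{e=uv}(1+t_e\sigma_u\sigma_v)$ with $\sigma_o=1$, which is proportional to $\mu_\theta(\sigma)$. So~\ref{C} holds, and Theorem~\ref{thm:reduction} completes the proof.
\end{proof}

\end{document}
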